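\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\begin{document}

\title{$L^2$-stability of NLS solutions with infinitely many solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite multisolitons of the focusing cubic nonlinear Schr\"odinger (NLS) equation on the line are known to be stable in $L^2(\R)$, with constants that depend on the number of solitons and on their eigenvalues. We show that solutions made of infinitely many solitons are also stable, with no assumption beyond finite mass. More generally, we bound for all time the distance from an arbitrary $L^2$-solution to a pure soliton solution in terms of the mass that the solitons do not carry. No smallness is required. On bounded intervals the bound is independent of the number of solitons and of their eigenvalues. On the whole line its dependence on the number of solitons is of optimal order. The proof rests on a differential identity for the quotient of two Jost matrices.
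\end{abstract}

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger equation
\begin{equation}
\label{NLS}
iu_t+u_{xx}+2|u|^2u=0\,,\qquad u:\R\times\R\to\C\,. \tag{NLS}
\end{equation}
By a solution we mean one in the class $C(\R;L^2)\cap L^8_{loc}(\R;L^4)$. Every initial datum in $L^2$ generates a unique solution, which conserves the mass $\|u\|_{L^2}^2$ and depends continuously on the datum on compact time intervals \cite{T}.

The solitons contained in $u$ are detected by the Zakharov--Shabat system \cite{ZS}
\begin{equation}
\label{ZS}
\partial_x\psi=A_u\psi\,,\qquad
A_u=\begin{bmatrix}-i\lambda&u\\-\bar u&i\lambda\end{bmatrix}.
\end{equation}
Its inverse transmission coefficient $a_u(\lambda)$ is holomorphic in the upper half-plane $\C_+$ and is conserved by \eqref{NLS}. We call the zeros $z_j$ of $a_u$, repeated according to multiplicity, the \emph{eigenvalues} of $u$, and we write $\eta_j=\Im z_j$. They satisfy
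\begin{equation}
\label{mass-ineq}
4\sum_j\eta_j\le\|u\|_{L^2}^2\,.
\end{equation}
If equality holds, we call $u$ a \emph{pure soliton state}, and the solution it generates a \emph{pure soliton solution}. With $N<\infty$ eigenvalues these are the $N$-solitons. For example, $k\sech(kx)$ has the single eigenvalue $ik/2$. There are also pure soliton states with infinitely many eigenvalues, in which case $\eta_j\to0$.

Mizumachi and Pelinovsky \cite{MP} proved by a B\"acklund transformation that a solution which starts $\varepsilon$-close to a $1$-soliton in $L^2$ stays $C\varepsilon$-close to one fixed nearby $1$-soliton solution. Contreras and Pelinovsky \cite{CoP} extended this to multisolitons under weighted perturbations, and Cuccagna and Pelinovsky \cite{CuP} obtained asymptotic stability of $1$-solitons for weighted data. The strongest stability theorem known to us is due to Koch and Tataru \cite{KT}. It gives the conclusion of \cite{MP} for all $N$-solitons and in every $H^s$ with $s>-\frac12$. There $N$ is fixed, and the constants are uniform only for eigenvalues in a compact subset of $\C_+$. For the KdV equation, Killip and Vi\c{s}an \cite{KV} proved orbital stability of finite multisolitons in $H^{-1}$.

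Solutions with infinitely many solitons were constructed, under various conditions on the spectral data, in \cite{GKZ} for the KdV equation and in \cite{Kam,Sch} for \eqref{NLS}. We know of no stability theorem for such solutions of \eqref{NLS}. One cannot simply let $N\to\infty$ in \cite{KT}, because the eigenvalues leave every compact subset of $\C_+$ and the constants are not controlled.

Our first result is that all pure soliton solutions are stable in the sense of \cite{MP}.

\begin{theorem}
\label{thm-stab}
Let $Z=(z_j)$ be a finite or infinite sequence in $\C_+$ with $\sum\eta_j<\infty$, and let $\delta>0$. There exist $\varepsilon>0$ and a finite $N$, depending only on $Z$ and $\delta$, with the following property. If $v_*$ is a pure soliton state with eigenvalues $Z$ and $u$ is a solution with $\|u(0)-v_*\|_{L^2}<\varepsilon$, then there is an $N$-soliton solution $v$, with eigenvalues $z_1',\dots,z_N'$, such that
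\[
\sup_{t\in\R}\|u(t)-v(t)\|_{L^2}+\sum_{j\le N}|z_j'-z_j|+\sum_{j>N}\eta_j<\delta\,.
\]
\end{theorem}

The eigenvalues may be multiple, may have equal or unbounded real parts, and $\sum\eta_j$ may converge arbitrarily slowly.

Theorem~\ref{thm-stab} follows from an estimate which holds for every solution. Put
\[
\Omega_Z(m)=m+\sum_j m\log\Bigl(1+\frac{\eta_j}{m}\Bigr)\quad(m>0)\,,\qquad\Omega_Z(0)=0\,.
\]
The $j$-th term is continuous and increasing in $m\ge0$, is at most $\eta_j$, and is $1$-Lipschitz in $\eta_j$. Hence $\Omega_Z$ is continuous and increasing on $[0,\infty)$. In particular, $\Omega_Z(m)\to0$ as $m\to0$.

\begin{theorem}
\label{thm-main}
Let $u$ be any solution of \eqref{NLS}, let $Z=(z_j)$ be any finite or infinite sublist of its eigenvalues, and let
\[
m=\|u(0)\|_{L^2}^2-4\sum_j\eta_j\,.
\]
There is a pure soliton solution $v$, whose eigenvalues are exactly $Z$, such that for every $t\in\R$ and every bounded interval $I$,
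\begin{gather}
\label{est-local}
\|u(t)-v(t)\|_{L^2(I)}^2\le m\bigl(1+\|v(t)\|_{L^1(I)}\bigr)\le m\bigl(1+|I|^{1/2}\|u(0)\|_{L^2}\bigr)\,,\\
\label{est-global}
\|u(t)-v(t)\|_{L^2(\R)}^2\le C\,\Omega_Z(m)\,,
\end{gather}
where $C$ is an absolute constant. If $Z$ has $N<\infty$ entries, then also
\begin{equation}
\label{est-N}
\|u(t)-v(t)\|_{L^2(\R)}^2\le(1+\pi N)\,m\,.
\end{equation}
\end{theorem}

The same estimates produce infinite-soliton solutions without any restriction on the norming constants, which are defined in Section~\ref{sec:jost}.

\begin{corollary}
\label{cor}
Let $z_1,z_2,\dots\in\C_+$ be distinct with $\sum\eta_j<\infty$, and let $c_1,c_2,\dots$ be arbitrary nonzero numbers. The $N$-soliton solutions with data $(z_j,c_j)_{j\le N}$ converge in $L^2$, uniformly in $t\in\R$, to a pure soliton solution with eigenvalues $(z_j)$.
\end{corollary}

\begin{remark}
The last bound in \eqref{est-local} involves neither the number of solitons nor their eigenvalues. No such bound holds on the whole line: Lemma~\ref{lem-sharp} shows that the factor $1+\pi N$ in \eqref{est-N} cannot be replaced by any number less than $1+N$.
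\end{remark}

\begin{remark}
For data at distance $\varepsilon$ from a given $N$-soliton, we have $m=O(\varepsilon^2)$ (Remark~\ref{rem-lip}). Thus \eqref{est-N} contains the Lipschitz estimate in $L^2$ of \cite{MP,KT}. For infinite $Z$ with $\eta_j=O(j^{-p})$ and $p>1$, comparison with an integral gives $\Omega_Z(m)=O(m^{1-1/p})$ as $m\to0$. Remark~\ref{rem-holder} gives a class of infinite-soliton solutions for which the bound is H\"older in $\varepsilon$ as well.
\end{remark}

We do not remove the solitons one at a time. Instead, we let $v$ have the same discrete scattering data as $u$, and we divide the Jost matrix of $u$ by that of $v$. The quotient has no poles. It yields a nonnegative $2\times2$ matrix $G(x)$ such that
\begin{equation}
\label{key}
\tr G=m\,,\qquad \partial_xG_{11}=|u-v|^2+2\Re(\bar v\,G_{12})\,.
\end{equation}
Quotients of this kind are familiar from the dressing method, and for $v=0$ the identity \eqref{key} is a local form of the classical trace formula \cite{FT}. The use of a deficit in a trace formula to measure the distance to multisolitons is the idea of \cite{KT,KV}. We have not seen \eqref{key} for $v\ne0$ in the literature.

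Section~\ref{sec:jost} collects the facts from scattering theory that we need. Section~\ref{sec:smooth} proves the estimates for Schwartz potentials and finitely many simple eigenvalues. Section~\ref{sec:limit} removes these restrictions and proves the results stated above. Section~\ref{sec:disc} lists some remaining questions.

\section{Jost functions for the NLS equation}
\label{sec:jost}

We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix. A prime on a function of $x$ denotes $\partial_x$. The Jost solutions of \eqref{ZS} are $e^{-i\lambda x}\phi$ and $e^{i\lambda x}\chi$, where
\begin{gather}
\label{phi}
\phi_1'=u\phi_2\,,\qquad\phi_2'=2i\lambda\phi_2-\bar u\phi_1\,,\qquad\phi(-\infty)={}^t(1,0)\,,\\
\label{chi}
\chi_1'=-2i\lambda\chi_1+u\chi_2\,,\qquad\chi_2'=-\bar u\chi_1\,,\qquad\chi(+\infty)={}^t(0,1)\,.
\end{gather}
The Jost matrix $J_u=[\phi,\chi]$ has the $x$-independent determinant $a_u(\lambda)$. When the potential must be indicated, we write $\phi^u$ and $\chi^u$. The following lemma is standard, and we include its proof for large $L^2$-potentials.

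\begin{lemma}
\label{lem-jost}
Let $u\in L^2$ and $\kappa=\Im\lambda>0$.
\begin{enumerate}
\item[(i)] Problems \eqref{phi} and \eqref{chi} have unique solutions. They are holomorphic in $\lambda$, vanish nowhere, and satisfy $|\phi|,|\chi|\le1$. Moreover $\phi(+\infty)={}^t(a_u,0)$, $\chi(-\infty)={}^t(0,a_u)$, and $a_u\not\equiv0$.
\item[(ii)] The functions $\phi_1,\chi_2\in L^\infty$ and $\phi_2,\chi_1\in L^2\cap L^\infty$ are Lipschitz in $u$ on bounded subsets of $L^2$, locally uniformly in $\lambda$.
\item[(iii)] Every bounded solution of the differential equations in \eqref{phi} is a multiple of $\phi$, and likewise for \eqref{chi} and $\chi$.
\item[(iv)] If $v\in L^2$ and $w=u-v$, then
\begin{equation}
\label{a-diff}
a_u-a_v=\int_\R\bigl(w\,\phi^u_2\chi^v_2+\bar w\,\phi^u_1\chi^v_1\bigr)dx\,,\qquad|a_u-a_v|\le\kappa^{-1/2}\|w\|_{L^2}\,.
\end{equation}
\end{enumerate}
\end{lemma}

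\begin{proof}
We solve \eqref{phi} in the form
\[
\phi_2(x)=-\int_{-\infty}^xe^{2i\lambda(x-y)}\overline{u(y)}\phi_1(y)\,dy\,,\qquad
\phi_1=1+\int_{-\infty}^xu\phi_2\,dy=:1+T\phi_1\,.
\]
By Young's inequality, the function $|u(x)|\int_{-\infty}^xe^{-2\kappa(x-y)}|u(y)|dy$ has $L^1$-norm at most $\|u\|_{L^2}^2/2\kappa$. Since $T$ is a Volterra operator, it follows that
\[
\|T^n\|_{L^\infty\to L^\infty}\le\frac1{n!}\Bigl(\frac{\|u\|_{L^2}^2}{2\kappa}\Bigr)^n.
\]
The Neumann series gives existence, holomorphy and (ii). The function $\phi_2$ tends to zero at $\pm\infty$, being a convolution of two $L^2$-functions, and $\phi_1'\in L^1$. The same arguments apply to $\chi$. Evaluating $\det J_u$ at $\pm\infty$ gives the limits in (i), and the series shows that $a_u(i\kappa)\to1$ as $\kappa\to\infty$. Next,
\begin{equation}
\label{monotone}
(|\phi|^2)'=-4\kappa|\phi_2|^2\,,\qquad(|\chi|^2)'=4\kappa|\chi_1|^2\,.
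\end{equation}
Hence $|\phi|,|\chi|\le1$ and $\|\phi_2\|_{L^2},\|\chi_1\|_{L^2}\le(4\kappa)^{-1/2}$.

The determinant of two solutions of the equations in \eqref{phi} is a multiple of $e^{2i\lambda x}$. It therefore vanishes if both are bounded near $-\infty$. This proves (iii) and uniqueness for $\phi$, and $\chi$ is treated in the same way at $+\infty$. Finally, the integrand in \eqref{a-diff} is the derivative of $\det[\phi^u,\chi^v]$, which tends to $a_u$ at $+\infty$ and to $a_v$ at $-\infty$.
\end{proof}

For Schwartz potentials we use three classical facts \cite{ZS,FT}. See \cite{HNT} for the persistence of regularity and decay.

\begin{enumerate}
\item[(S1)] The matrix $J_u$ is continuous up to the real $\lambda$-axis. For each $x$, as $\lambda\to\infty$ in $\overline{\C_+}$,
\[
J_u=I+\frac{H_u(x)}{2i\lambda}+O(|\lambda|^{-2})\,,\qquad
H_u(x)=\begin{bmatrix}\int_{-\infty}^x|u|^2&u(x)\\[2pt]\overline{u(x)}&\int_x^\infty|u|^2\end{bmatrix}.
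\]
In particular, $a_u=1+\|u\|_{L^2}^2/(2i\lambda)+O(|\lambda|^{-2})$. For $\lambda=\xi\in\R$ we have $|\phi|=|\chi|=1$ and $|\chi^*\phi|=|b(\xi)|$, where $b$ is a Schwartz function with $|a_u|^2+|b|^2=1$.
\item[(S2)] At a zero $z_j$ of $a_u$ we have $\phi=c_je^{2iz_jx}\chi$, with a \emph{norming constant} $c_j\ne0$. The flow of \eqref{NLS} preserves the Schwartz class and $a_u$. At a simple zero, $c_j(t)=c_j(0)e^{4iz_j^2t}$.
\item[(S3)] Given distinct $z_1,\dots,z_N\in\C_+$ and nonzero $c_1,\dots,c_N$, there is a Schwartz potential $v$, the $N$-soliton with data $(z_j,c_j)$, which has these norming constants and satisfies
\[
a_v(\lambda)=B_Z(\lambda):=\prod_j\frac{\lambda-z_j}{\lambda-\bar z_j}\,.
\]
\end{enumerate}

For the potential in (S3), fact (S1) shows that $\|v\|_{L^2}^2=4\sum\eta_j$ and that $J_v$ is unitary for real $\lambda$. The $j$-th factor of $B_Z$ differs from $1$ by at most $2\eta_j/\Im\lambda$, so $B_Z$ is also defined for infinite $Z$ with $\sum\eta_j<\infty$. By (S2), \eqref{a-diff} and continuous dependence, $a_u$ is conserved by every $L^2$-solution.

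\begin{lemma}
\label{lem-trace}
If $u$ is a Schwartz function with eigenvalues $(z_j)$ and $\kappa>0$, then
\begin{equation}
\label{K}
K_u(\kappa):=\frac1\pi\int_\R\log\frac{1}{|a_u(\xi+i\kappa)|^2}\,d\xi=\|u\|_{L^2}^2-4\sum_j(\eta_j-\kappa)_+\,.
\end{equation}
Inequality \eqref{mass-ineq} holds for every $u\in L^2$.
\end{lemma}

\begin{proof}
There are finitely many zeros with $\eta_j\ge\kappa$. Divide $a_u$ by $\prod_{\eta_j>\kappa}(\lambda-z_j)/(\lambda-\bar z_j-2i\kappa)$, which is unimodular on the line $\Im\lambda=\kappa$. The quotient has a holomorphic logarithm above this line, with at worst logarithmic singularities on it. At infinity the logarithm equals $M/(2i\lambda)+O(|\lambda|^{-2})$, where $M$ is the right side of \eqref{K}. By Cauchy's theorem, its principal value integral along the line is $-\pi M/2$. Taking real parts gives \eqref{K}.

Since $|a_u|\le1$, we have $K_u\ge0$, and $\kappa\to0$ gives \eqref{mass-ineq}. For $u\in L^2$, approximate by Schwartz functions and apply \eqref{a-diff} and Hurwitz's theorem to each finite sublist of eigenvalues.
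\end{proof}

\section{From a smooth potential to its soliton part}
\label{sec:smooth}

Time plays no role in this section. Let $u$ be a Schwartz function. Let $Z=(z_1,\dots,z_N)$ consist of distinct simple zeros of $a_u$, with norming constants $c_j$, and let $v$ be the $N$-soliton with data $(z_j,c_j)$. Put $m=\|u\|_{L^2}^2-\|v\|_{L^2}^2$.

\begin{proposition}
\label{prop}
For every interval $I$,
\[
\|u-v\|_{L^2(I)}^2\le m\bigl(1+\|v\|_{L^1(I)}\bigr)\,.
\]
Moreover, $\|u-v\|_{L^2}^2\le(1+\pi N)m$, and $\|u-v\|_{L^2}^2\le C\,\Omega_Z(m)$ with an absolute constant $C$.
\end{proposition}

The proposition will be proved at the end of the section, after three lemmas. The first is the main step.

\begin{lemma}
\label{lem-key}
The matrix $E=J_uJ_v^{-1}$ is holomorphic in $\lambda\in\C_+$. The nonnegative matrix
\[
G(x)=\frac1\pi\int_\R\bigl(E(x,\xi)-I\bigr)^*\bigl(E(x,\xi)-I\bigr)\,d\xi
\]
satisfies \eqref{key}. In addition,
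\begin{equation}
\label{E-bound}
|E(x,\lambda)-I|^2\le\frac{m}{4\Im\lambda}\,.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $B_ZE$ is the product of $J_u$ and the adjugate of $J_v$, that is,
\[
B_ZE=\phi^u\,(\chi^v_2,-\chi^v_1)+\chi^u\,(-\phi^v_2,\phi^v_1)\,.
\]
At $\lambda=z_j$, both potentials satisfy $\phi=c_je^{2iz_jx}\chi$ with the same $c_j$, so the right side vanishes. The zeros of $B_Z$ are simple. Thus $E$ is holomorphic in $\C_+$ and continuous in its closure.

Put $F=E-I$ and $H=H_u-H_v$. By (S1), $F=H/(2i\lambda)+O(|\lambda|^{-2})$. Cauchy's theorem gives $\mathrm{p.v.}\!\int_\R F\,d\xi=-\pi H/2$. Since $H$ is Hermitian,
\[
\int_\R(F+F^*)\,d\xi=-\pi H\,.
\]
For real $\lambda=\xi$, the matrix $J_v$ is unitary, and therefore
\[
W:=E^*E-I=J_v\,(J_u^*J_u-I)\,J_v^*\,.
\]
The columns of $J_u$ are unit vectors, so $\tr W=0$ and $|W|=\sqrt2\,|b(\xi)|$. In particular, $W$ is integrable in $\xi$, uniformly in $x$. From $F^*F=W-F-F^*$ we obtain
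\begin{equation}
\label{GPH}
G=P+H\,,\qquad P=\frac1\pi\int_\R W\,d\xi\,.
\end{equation}
Hence $\tr G=\tr H=m$.

With $\sigma_3=\diag(1,-1)$, we have $J_u'=A_uJ_u+i\lambda J_u\sigma_3$, and the same equation holds for $v$. It follows that $E'=A_uE-EA_v$. For real $\lambda$, both $A_u$ and $A_v$ are skew-Hermitian, so $W'=A_vW-WA_v$. The $(1,1)$ entry of this equation does not contain $\xi$ explicitly:
\[
W_{11}'=vW_{21}+\bar vW_{12}=2\Re(\bar vW_{12})\,.
\]
By Fubini's theorem, $P_{11}'=2\Re(\bar vP_{12})$. Also $H_{11}'=|u|^2-|v|^2$, and $P_{12}=G_{12}-(u-v)$ by \eqref{GPH}. Therefore
\[
G_{11}'=|u|^2-|v|^2-2\Re\bigl(\bar v(u-v)\bigr)+2\Re(\bar vG_{12})=|u-v|^2+2\Re(\bar vG_{12})\,.
\]
Finally, the entries of $F$ belong to the Hardy space $H^2(\C_+)$, and $\int_\R|F|^2d\xi=\pi m$. Cauchy's formula and the Schwarz inequality give \eqref{E-bound}.
\end{proof}

The second lemma is a nonlinear counterpart of the bound for the $L^1$-norm of a Hankel kernel by the sum of its singular values \cite{GCP}.

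\begin{lemma}
\label{lem-L1}
Every $N$-soliton $v$ with distinct eigenvalues satisfies $\|v\|_{L^1}\le\pi N$.
\end{lemma}

\begin{proof}
We first recall the explicit formula for $v$. Since $J_v$ is unitary on the real axis, $\phi/a_v={}^t(\bar\chi_2,-\bar\chi_1)$ there. Thus $\phi/a_v$ extends to a rational function of $\lambda$, whose only poles are the $z_k$. Its residues are $\gamma_k\chi(z_k)$, where
\[
\gamma_k(x)=\frac{c_ke^{2iz_kx}}{\partial_\lambda B_Z(z_k)}\,.
\]
Writing $X_k=\chi_1(z_k)$ and $Y_k=\chi_2(z_k)$, we obtain
\[
\chi_1(\lambda)=-\sum_k\frac{\bar\gamma_k\bar Y_k}{\lambda-\bar z_k}\,,\qquad
\chi_2(\lambda)=1+\sum_k\frac{\bar\gamma_k\bar X_k}{\lambda-\bar z_k}\,.
\]
Let $D=\diag(\gamma_k)$ and $\one={}^t(1,\dots,1)$. Let $\mathcal C_{jk}=i/(z_j-\bar z_k)$. This is the Gram matrix of the functions $e^{iz_js}$ in $L^2(0,\infty)$, so it is positive definite. Setting $\lambda=z_j$ above gives $X=i\mathcal C\bar D\bar Y$ and $Y=\one-i\mathcal C\bar D\bar X$. Since $v=\lim_{\lambda\to\infty}2i\lambda\chi_1$, we have
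\[
(I+\mathcal C\bar D\bar{\mathcal C}D)Y=\one\,,\qquad\bar v=2i\,{}^t\one\,DY\,.
\]
Put $S=\mathcal C^{1/2}$, $h=S^{-1}\one$ and $\Gamma={}^tS\,DS$. The matrix $\Gamma$ is invertible and complex symmetric, and $\Gamma^*\Gamma=S\bar D\bar{\mathcal C}DS$. Hence
\begin{equation}
\label{formula}
\bar v=2i\,{}^th\,\Gamma\,(I+\Gamma^*\Gamma)^{-1}h\,.
\end{equation}
The $(j,k)$ entry of $\bar D\bar{\mathcal C}D$ is $i\bar\gamma_j\gamma_k/(z_k-\bar z_j)$, and its derivative is $-2\bar\gamma_j\gamma_k$. Because ${}^t\one\,DS={}^th\,\Gamma$, this gives
\begin{equation}
\label{rank-one}
(\Gamma^*\Gamma)'=-2\,({}^th\,\Gamma)^*({}^th\,\Gamma)\,.
\end{equation}

Fix $x$. By the Autonne--Takagi factorization, there are an orthonormal basis $(e_j)$ and numbers $s_j>0$ with $\Gamma e_j=s_j\bar e_j$. Then $\Gamma^*\Gamma e_j=s_j^2e_j$. Put $h_j={}^th\,\bar e_j$, so that $h=\sum h_je_j$. The function $\Theta=\tr\arctan\sqrt{\Gamma^*\Gamma}$ is smooth in $x$. By \eqref{formula} and \eqref{rank-one},
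\[
\bar v=2i\sum_j\frac{s_jh_j^2}{1+s_j^2}\,,\qquad
\Theta'=\sum_j\frac{e_j^*(\Gamma^*\Gamma)'e_j}{2s_j(1+s_j^2)}=-\sum_j\frac{s_j|h_j|^2}{1+s_j^2}\,.
\]
Thus $|v|\le-2\Theta'$. The lemma follows, since $0\le\Theta\le\pi N/2$.
\end{proof}

These two lemmas do not suffice for infinitely many solitons, because $N\sum_{j>N}\eta_j$ need not tend to zero. The third lemma shows that, outside a controlled number of intervals, the mass of a potential is bounded by $K_u(\kappa)$.

\begin{lemma}
\label{lem-conc}
Let $u$ be a Schwartz function and $\kappa>0$. If $I$ runs over a partition of $\R$ into intervals of length $1/\kappa$, then
\[
\sum_I\min\bigl(\|u\|_{L^2(I)}^2,\kappa\bigr)\le48\pi K_u(\kappa)\,.
\]
\end{lemma}

\begin{proof}
For $\lambda=\xi+i\kappa$, put
\[
\rho=\frac{|\phi_2|^2}{|\phi|^2}\,,\qquad f=\frac{\phi_2\bar\phi_1}{|\phi|^2}\,,\qquad p(x)=\int_\R\rho(x,\xi)\,d\xi\,.
\]
Then $|f|^2\le\rho$ and $\rho^2\le\rho$. So both $f(x,\cdot)$ and $\rho(x,\cdot)$ have $L^2(d\xi)$-norm at most $p(x)^{1/2}$. By \eqref{monotone}, $(\log|\phi|^2)'=-4\kappa\rho$. Since $|\phi|$ decreases from $1$ to $|a_u|$,
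\begin{equation}
\label{p-int}
\int_\R p\,dx=\frac{\pi K_u(\kappa)}{4\kappa}\,.
\end{equation}
From \eqref{phi} we compute $f'=2i\xi f-(1-2\rho)(2\kappa f+\bar u)$. Hence, for $x_1<x_2$,
\begin{equation}
\label{f-int}
\int_{x_1}^{x_2}e^{-2i\xi x}\bar u\,dx=-\Bigl[e^{-2i\xi x}f\Bigr]_{x_1}^{x_2}+\int_{x_1}^{x_2}e^{-2i\xi x}\bigl(2\rho\bar u-2\kappa(1-2\rho)f\bigr)dx\,.
\end{equation}

Let $\mu_I$ be the integral of $p$ over $I$ and its two neighbors. Choose $x_1$ in the left neighbor and $x_2$ in the right neighbor so that $p(x_1),p(x_2)\le\kappa\mu_I$. Put $R=\|u\|_{L^2(x_1,x_2)}$. We take $L^2(d\xi)$-norms in \eqref{f-int}, using Plancherel's theorem on the left and the Minkowski and Schwarz inequalities on the right. This yields
\[
\sqrt\pi\,R\le2(\kappa\mu_I)^{1/2}+2R\,\mu_I^{1/2}+2\sqrt3\,(\kappa\mu_I)^{1/2}\,.
\]
If $\mu_I\le\frac14$, the middle term can be absorbed, and $\|u\|_{L^2(I)}^2\le R^2\le64\kappa\mu_I$. If $\mu_I>\frac14$, then $\kappa<4\kappa\mu_I$. In both cases
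\[
\min\bigl(\|u\|_{L^2(I)}^2,\kappa\bigr)\le64\kappa\mu_I\,.
\]
Now sum over $I$, using $\sum_I\mu_I=3\int p\,dx$ and \eqref{p-int}.
\end{proof}

\noindent\textbf{Proof of Proposition~\ref{prop}.}
Since $G\ge0$ and $\tr G=m$, we have $0\le G_{11}\le m$ and $|G_{12}|\le m/2$. Integrating \eqref{key} over $I$ gives the first estimate. The second follows by taking $I=\R$ and using Lemma~\ref{lem-L1}.

For the third estimate we may assume $m>0$, since otherwise $u=v$. Below, $\lesssim$ denotes an inequality up to an absolute constant. By \eqref{K},
\[
K_v(\kappa)=4\sum_{j\le N}\min(\eta_j,\kappa)\,,\qquad K_u(\kappa)\le m+K_v(\kappa)\,.
\]
As $\min(r,1)\le2\log(1+r)$ for $r\ge0$, it follows that $K_u(m)+K_v(m)\lesssim\Omega_Z(m)$.

Partition $\R$ into intervals of length $1/m$. Call an interval $I$ \emph{heavy} if $\|u\|_{L^2(I)}^2>m$ or $\|v\|_{L^2(I)}^2>m$. Let $n$ be the number of heavy intervals and $\Sigma$ their union. Lemma~\ref{lem-conc}, applied to $u$ and to $v$ with $\kappa=m$, gives
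\begin{equation}
\label{light}
mn+\|u\|_{L^2(\R\setminus\Sigma)}^2+\|v\|_{L^2(\R\setminus\Sigma)}^2\lesssim\Omega_Z(m)\,.
\end{equation}
The first estimate of the proposition, applied on each heavy interval, gives
\begin{equation}
\label{heavy}
\|u-v\|_{L^2(\Sigma)}^2\le mn+m\|v\|_{L^1(\Sigma)}\,.
\end{equation}

It remains to bound the last term. On an interval $I$ of length $1/s$,
\[
s^2\,\bigl|I\cap\{|v|>s\}\bigr|\le\min\bigl(\|v\|_{L^2(I)}^2,s\bigr)\,.
\]
So Lemma~\ref{lem-conc} implies $|\{|v|>s\}|\lesssim s^{-2}K_v(s)$ for all $s>0$. Since $m|\Sigma|=n$,
\[
\|v\|_{L^1(\Sigma)}\le n+\int_m^\infty|\{|v|>s\}|\,ds\lesssim n+\sum_j\int_m^\infty\frac{\min(\eta_j,s)}{s^2}\,ds\,.
\]
With $r=\eta_j/m$, the $j$-th integral equals $\min(r,1)+\log_+r\le3\log(1+r)$. Hence $m\|v\|_{L^1(\Sigma)}\lesssim\Omega_Z(m)$. Together with \eqref{light} and \eqref{heavy}, this proves the third estimate.
\qed

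\section{From finitely many solitons to infinitely many}
\label{sec:limit}

The constants in Proposition~\ref{prop} do not deteriorate when eigenvalues collide or approach the real axis. We can therefore reach general data by approximation.

\begin{lemma}
\label{lem-approx}
Let $u_0\in L^2$, and let $Z=(z_j)$ be a sublist of its eigenvalues with $N\le\infty$ entries. Put $N_n=\min(n,N)$. There exist $u_{0,n}\in C_c^\infty(\R)$ and lists $Z_n=(z_{j,n})_{j\le N_n}$ of distinct simple zeros of $a_{u_{0,n}}$ such that
\[
\|u_{0,n}-u_0\|_{L^2}+\sum_{j\le N_n}|z_{j,n}-z_j|\to0\,.
\]
\end{lemma}

\begin{proof}
Fix $n$. By \eqref{a-diff} and Hurwitz's theorem, there is $w\in C_c^\infty$ with $\|w-u_0\|_{L^2}<1/n$ such that $a_w$ has zeros, counted with multiplicity, within $n^{-2}$ of $z_1,\dots,z_{N_n}$ respectively. It suffices to split these finitely many zeros into simple ones by an arbitrarily small perturbation.

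For $g\in C_c^\infty$ and real $s$, the function $a_{w+sg}(\lambda)$ is the restriction of an entire function $a(\lambda,s)$. Indeed, the potential is compactly supported, and \eqref{phi} depends holomorphically on $\lambda$ and $s$ when its coefficients are written as $w+sg$ and $\bar w+s\bar g$. By \eqref{a-diff},
\[
\partial_sa(\lambda,0)=\int_\R\bigl(g\,\phi^w_2\chi^w_2+\bar g\,\phi^w_1\chi^w_1\bigr)dx\,.
\]
At a zero $\zeta$ of $a_w$, the vectors $\phi^w$ and $\chi^w$ are nonzero and parallel. The right side is then a nonzero real-linear functional of $g$. Choose $g$ outside the kernels of these finitely many functionals.

Near each point $(\zeta,0)$ we can now write $a(\lambda,s)$ as a nonvanishing factor times $s-\sigma(\lambda)$, where $\sigma$ is holomorphic and $\sigma(\zeta)=0$. The function $\sigma$ is not constant, because $a_w\not\equiv0$. So its derivative does not vanish in a punctured disc around $\zeta$. Hence, for small real $s\ne0$, all zeros of $a(\cdot,s)$ near $\zeta$ are simple. By Hurwitz's theorem, their number is the multiplicity of $\zeta$.
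\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm-main}.}

(Step 1): \emph{Smooth solutions.} Apply Lemma~\ref{lem-approx} to $u_0=u(0)$, and let $u_n$ be the solution with datum $u_{0,n}$. Let $v_n$ be the solution that starts from the multisoliton with eigenvalues $Z_n$ and the norming constants of $u_{0,n}$. By (S2), the norming constants of $u_n(t)$ and $v_n(t)$ on $Z_n$ agree for all $t$. Thus Proposition~\ref{prop} applies to $u_n(t)$ and $v_n(t)$ at every time, with
\[
m_n=\|u_{0,n}\|_{L^2}^2-4\sum_j\Im z_{j,n}\to m\,.
\]

(Step 2): \emph{No soliton is lost in the limit.} In this step all potentials are taken at $t=0$. We have $\|v_n\|_{L^2}^2\to4\sum\eta_j$, and $B_{Z_n}\to B_Z$ locally uniformly in $\C_+$. After passing to a subsequence, $v_n$ converges weakly in $L^2$ to some $v_0$. By Montel's theorem, we may also assume that
\[
\phi^{v_n}(0,\lambda)\to\Phi(\lambda)\,,\qquad\chi^{v_n}(0,\lambda)\to\Xi(\lambda)
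\]
locally uniformly in $\C_+$. Then $\det[\Phi,\Xi]=B_Z$.

The relation $J_{u_n}=E_nJ_{v_n}$ and the bound \eqref{E-bound} give
\[
|\phi^{u_n}(0,\lambda)|\le\Bigl(1+\sqrt{\frac{m_n}{4\Im\lambda}}\,\Bigr)|\phi^{v_n}(0,\lambda)|\,.
\]
By Lemma~\ref{lem-jost}, the left side tends to $|\phi^{u_0}(0,\lambda)|>0$. Therefore $\Phi$ has no zeros in $\C_+$. The same argument applies to $\Xi$.

Fix $\lambda\in\C_+$. The functions $\phi^{v_n}(\cdot,\lambda)$ are bounded by $1$, and their derivatives are bounded in $L^2_{loc}$. A subsequence thus converges locally uniformly in $x$. The limit is a bounded solution of the equations in \eqref{phi} with potential $v_0$, and it equals $\Phi(\lambda)$ at $x=0$. By Lemma~\ref{lem-jost}(iii), and the same argument for $\chi$,
\[
\Phi(\lambda)=\alpha(\lambda)\,\phi^{v_0}(0,\lambda)\,,\qquad\Xi(\lambda)=\beta(\lambda)\,\chi^{v_0}(0,\lambda)\,.
\]
All four vectors are holomorphic and nowhere zero, so the scalars $\alpha$ and $\beta$ are holomorphic and nowhere zero. Taking determinants gives $B_Z=\alpha\beta\,a_{v_0}$. Hence the eigenvalues of $v_0$ are exactly $Z$, with the right multiplicities. By \eqref{mass-ineq},
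\[
\|v_0\|_{L^2}^2\ge4\sum_j\eta_j=\lim_{n\to\infty}\|v_n\|_{L^2}^2\,.
\]
It follows that $v_n\to v_0$ strongly in $L^2$ and that $v_0$ is a pure soliton state. By \eqref{a-diff}, $a_{v_0}=B_Z$.

(Step 3): \emph{Passage to the limit.} Let $v$ be the solution with datum $v_0$. For each $t$, continuous dependence gives $u_n(t)\to u(t)$ and $v_n(t)\to v(t)$ in $L^2$. The first two estimates of Proposition~\ref{prop} then yield the first inequality in \eqref{est-local}, and \eqref{est-N}. The second inequality in \eqref{est-local} follows from $\|v(t)\|_{L^2}\le\|u(0)\|_{L^2}$. Finally,
\[
\Omega_{Z_n}(m_n)\le\Omega_Z(m_n)+\sum_{j\le N_n}|z_{j,n}-z_j|\to\Omega_Z(m)\,,
\]
which gives \eqref{est-global}.
\qed

\begin{remark}
\label{rem-pure}
If $u_0$ is itself a pure soliton state and $Z$ lists all its eigenvalues, then $m=0$ and $u_0=v_0$. So every pure soliton state has $a_{u_0}=B_Z$. If moreover $Z$ is finite and consists of distinct points, then $u_0$ is one of the $N$-solitons in (S3). Indeed, the norming constants of $u_{0,n}$ converge by Lemma~\ref{lem-jost}(ii), and formula \eqref{formula} is continuous in the data.
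\end{remark}

\noindent\textbf{Proof of Theorem~\ref{thm-stab}.}
Let $\tau>0$, and choose $N$ with $\sum_{j>N}\eta_j<\tau$. Surround the distinct points among $z_1,\dots,z_N$ by disjoint closed discs in $\C_+$ that have radius less than $\tau/N$ and contain no other zeros of $B_Z$. By Remark~\ref{rem-pure} and \eqref{a-diff},
\begin{equation}
\label{rouche}
|a_{u(0)}(\lambda)-B_Z(\lambda)|\le\varepsilon\,(\Im\lambda)^{-1/2}\,.
\end{equation}
Take $\varepsilon\in(0,\tau)$, depending only on $Z$ and $\tau$, so small that the right side is less than $|B_Z|$ on the boundaries of the discs. By Rouch\'e's theorem, $u$ has a sublist of eigenvalues $Z'=(z_1',\dots,z_N')$ with $\sum_{j\le N}|z_j'-z_j|<\tau$. Since $\|v_*\|_{L^2}^2=4\sum\eta_j$,
\[
m=\|u(0)\|_{L^2}^2-4\sum_{j\le N}\Im z_j'\le2\tau\|v_*\|_{L^2}+\tau^2+8\tau=:m_\tau\,.
\]
Theorem~\ref{thm-main} provides an $N$-soliton solution $v$ with eigenvalues $Z'$ such that
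\[
\sup_{t\in\R}\|u(t)-v(t)\|_{L^2}^2\le C\,\Omega_{Z'}(m)\le C\bigl(\Omega_Z(m_\tau)+\tau\bigr)\,.
\]
The right side depends only on $Z$ and $\tau$, and it tends to zero with $\tau$. It remains to choose $\tau$ small.
\qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}.}
Let $v^N$ be the solution with initial data $(z_j,c_j)_{j\le N}$. For $N'>N$, Proposition~\ref{prop} applies to the pair $v^{N'}(t)$, $v^N(t)$ at every time. It gives
\[
\sup_{t\in\R}\|v^{N'}(t)-v^N(t)\|_{L^2}^2\le C\,\Omega_Z\Bigl(4\sum_{j>N}\eta_j\Bigr)\to0\quad\text{as }N\to\infty\,.
\]
The limit $v$ is a solution by continuous dependence. Its mass is $4\sum\eta_j$, and $a_v=B_Z$ by \eqref{a-diff}.
\qed

\begin{remark}
\label{rem-lip}
Let $v_*$ be an $N$-soliton with $N<\infty$, and let $u(0)=v_*+w$ with $w$ small. Take for $Z$ the $N$ eigenvalues of $u$ near those of $v_*$. By \eqref{a-diff} and Lemma~\ref{lem-jost}(ii), $a_{u(0)}-a_{v_*}$ is a real-linear function of $w$ plus $O(\|w\|_{L^2}^2)$, locally uniformly in $\lambda$. Since
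\[
\sum_jz_j=\frac1{2\pi i}\oint\lambda\,\frac{\partial_\lambda a_{u(0)}}{a_{u(0)}}\,d\lambda\,,
\]
the number $m$ is also a real-linear function of $w$ plus $O(\|w\|_{L^2}^2)$. The linear part vanishes because $m\ge0$. So \eqref{est-N} gives $\sup_t\|u(t)-v(t)\|_{L^2}=O(\|w\|_{L^2})$.
\end{remark}

\begin{remark}
\label{rem-holder}
Suppose that $\sum\sqrt{\eta_j}<\infty$ and that $Z$ satisfies Carleson's condition
\[
\inf_j\prod_{k\ne j}\Bigl|\frac{z_j-z_k}{z_j-\bar z_k}\Bigr|>0\,.
\]
Then the proof of Theorem~\ref{thm-stab} gives a rate, with constants depending on $Z$. By the Schwarz--Pick lemma, $|B_Z(\lambda)|\ge c|\lambda-z_j|/\eta_j$ on disjoint discs $|\lambda-z_j|\le c\eta_j$. By \eqref{rouche}, each $z_j$ with $\eta_j\ge C_1\varepsilon^2$ has an eigenvalue of $u$ within distance $C_2\varepsilon\sqrt{\eta_j}$. The other $z_j$ satisfy $\eta_j\le\sqrt{C_1}\,\varepsilon\sqrt{\eta_j}$. Hence $m=O(\varepsilon)$. Since $\log(1+r)\le\sqrt r$, we have $\Omega_Z(m)\le m+\sqrt m\sum\sqrt{\eta_j}$. Therefore $\sup_t\|u(t)-v(t)\|_{L^2}=O(\varepsilon^{1/4})$.
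\end{remark}

Our last lemma shows that the growth in $N$ of \eqref{est-N} is of the right order.

\begin{lemma}
\label{lem-sharp}
For every $N\ge1$ and $\delta>0$, there are a solution $u$ and a sublist $Z$ of $N$ of its eigenvalues, with $m=4$, such that every pure soliton solution $v$ with eigenvalues $Z$ satisfies
\[
\sup_{t\in\R}\|u(t)-v(t)\|_{L^2}^2\ge(1+N-\delta)\,m\,.
\]
\end{lemma}

\begin{proof}
We use the classical description of soliton collisions \cite{ZS,FT}. Suppose that the numbers $\xi_j=\Re z_j$ are distinct. As $t\to\pm\infty$, a multisoliton solution differs by $o(1)$ in $L^2$ from a sum of $1$-solitons with moduli $2\eta_j\sech\bigl(2\eta_j(x+4\xi_jt-x_j^\pm)\bigr)$, where
\[
x_j^+-x_j^-=\frac1{\eta_j}\sum_{k\ne j}\sgn(\xi_k-\xi_j)\log\Bigl|\frac{z_j-\bar z_k}{z_j-z_k}\Bigr|\,.
\]
Let $u$ be an $(N+1)$-soliton solution with eigenvalues $z_j=j\tau+i$, $0\le j\le N$, where $\tau>0$. Put $Z=(z_1,\dots,z_N)$. Each soliton has mass $4$, so $m=4$. By Remark~\ref{rem-pure}, the description above also applies to $v$.

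For $1\le j\le N$, the values of $x_j^+-x_j^-$ for $u$ and for $v$ differ in absolute value by
\[
d_j=\log\frac{|j\tau+2i|}{j\tau}\,,
\]
which tends to infinity as $\tau\to0$. Hence, in at least one time direction, the $j$-th solitons of $u$ and $v$ end up at least $d_j/2$ apart. In that direction they contribute $8-o(1)$ to $\|u-v\|_{L^2}^2$, where $o(1)$ refers to $\tau\to0$ and is uniform in $v$. The soliton with eigenvalue $z_0$ contributes $4$ in both directions. Solitons with different velocities are asymptotically orthogonal, so
\[
\liminf_{t\to+\infty}\|u(t)-v(t)\|_{L^2}^2+\liminf_{t\to-\infty}\|u(t)-v(t)\|_{L^2}^2\ge8+8N-o(1)\,.
\]
Taking $\tau$ small completes the proof.
\end{proof}

\section{Discussions}
\label{sec:disc}

Three questions are left open by our argument.

{\bf 1.} In the example of Lemma~\ref{lem-sharp}, $\Omega_Z(m)$ is comparable to $(1+N)m$, so \eqref{est-global} is attained there up to a constant. We do not know whether $\Omega_Z(m)$ can always be replaced by the smaller quantity $m+\sum\min(\eta_j,m)$. The logarithm enters only through the bound for $\|v\|_{L^1(\Sigma)}$ in the proof of Proposition~\ref{prop}. We also do not know the best constant in \eqref{est-N}, which lies between $1+N$ and $1+\pi N$.

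{\bf 2.} A potential can be reflectionless without being a pure soliton state. Bilman, Laurens and Miller \cite{BLM} showed that the rogue waves of infinite order have $a_u(\lambda)=\exp\bigl(\|u\|_{L^2}^2/(2i\lambda)\bigr)$, a singular inner function without zeros. Theorem~\ref{thm-main} counts all of their mass in $m$, and Theorem~\ref{thm-stab} does not apply to them.

{\bf 3.} For finitely many solitons, \cite{KT} also covers perturbations in $H^s$ with $-\frac12<s<0$. Our estimates use the mass and are confined to $L^2$. A version of \eqref{key} in which $G$ is defined with a weight in $\xi$ might extend Theorem~\ref{thm-stab} to this range.

\end{document}
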